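\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
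\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Isoperiodic sets of pairs of one-forms]{Connectedness of isoperiodic sets\\ of pairs of holomorphic one-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set of curves of genus $g$ on which two given cohomology classes are represented by holomorphic one-forms.
For almost every pair of classes satisfying Riemann's bilinear relations, we prove that this set is a connected submanifold of Torelli space of dimension $g-2$.
This extends the connectedness theorem of Calsamiglia, Deroin and Francaviglia from one form to a general pair of forms, the only other case in which general isoperiodic sets have positive dimension.
In particular, almost every leaf of the isoperiodic foliation of pairs is determined by its periods.
\end{abstract}

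\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Connectedness problem}
Fix $k$ linearly independent classes in the first complex cohomology of a closed oriented surface of genus $g$.
Their \emph{isoperiodic set} consists of the homologically marked curves on which all of them are classes of holomorphic one-forms.
The connectedness problem asks whether two such curves can always be deformed into each other inside this set.

For $k=1$, McMullen \cite{Mc14} treated genus two and three.
Calsamiglia, Deroin and Francaviglia \cite{CDF} then proved connectedness in every genus, in particular for all non-discrete periods.
Their theorem is known as the transfer principle, because it turns questions about the isoperiodic foliation into questions about a linear action of $\Sp(2g,\Z)$.

For $k$ classes, the expected dimension of the isoperiodic set is $3g-3-kg+k(k-1)/2$.
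This is positive only when $k\le2$, so the remaining case is that of pairs.
The corresponding foliation was defined by D\'eev \cite{De}.
If the periods of a pair form a lattice in $\C^2$, the isoperiodic set parametrizes curves in an abelian surface, and the problem is a form of the Severi problem for that surface, see \cite{Za}.
To our knowledge, connectedness has remained open for general pairs in every genus $g\ge4$.

The proof for one form pushes the curve to the boundary of the moduli space and argues by induction on the genus.
For a pair $(\omega_1,\omega_2)$ this meets two obstacles.
\begin{enumerate}
\item Cutting and pasting the flat surface of $\omega_1$ destroys $\omega_2$, and so does the action of $\mathrm{SL}_2(\R)$.
We have no surgery with which to move in an isoperiodic set.
\item A general isoperiodic set has no nodal curve in its boundary.
A non-separating node requires a cycle with zero periods.
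A separating node requires the relation $\int\omega_1\wedge\omega_2=0$ to hold on each side separately.
\end{enumerate}

We deal with (2) by keeping the periods fixed in $\R^4$ and varying the complex structure of $\R^4$.
The obstruction to a separating node then vanishes along certain divisors in the space of complex structures.
We must show that components of isoperiodic sets do not merge or split during this variation, although the family is not proper.
This is done in Section \ref{sec:deform} by Hodge theory along the leaves.
We deal with (1) by an ergodic argument, given in Section \ref{sec:dense}.

\subsection{Main results}
Let $H$ be a unimodular symplectic lattice of rank $2g$.
The Torelli space $\cT=\cT(H)$ is the complex manifold of smooth projective curves $X$ with a symplectic isomorphism $H\cong H^1(X,\Z)$.
Let $\mathcal P$ be the manifold of pairs $w=(w_1,w_2)\in H_\C^2$ satisfying Riemann's relations
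\[
\la w_1,w_2\ra=0,\qquad \bigl(\sqrt{-1}\,\la w_a,\overline{w}_b\ra\bigr)_{a,b}>0.
\]
For $w\in\mathcal P$ put
\[
\cT_w=\{X\in\cT\mid w_1,w_2\in H^{1,0}(X)\}.
\]

\begin{thm}\label{thm:main}
Let $g\ge2$.
There is a dense $G_\delta$ subset $\mathcal P'\subset\mathcal P$ of full Lebesgue measure such that, for every $w\in\mathcal P'$, the set $\cT_w$ is a non-empty connected complex manifold of dimension $g-2$.
\end{thm}

Forgetting the markings gives the transfer principle for general pairs.

\begin{cor}
Let $(X,\omega_1,\omega_2)$ be a curve with two holomorphic one-forms whose classes lie in $\mathcal P'$ for some marking.
It can be deformed with constant periods to $(X',\omega_1',\omega_2')$ if and only if there is a symplectic isomorphism $H^1(X,\Z)\to H^1(X',\Z)$ sending $[\omega_a]$ to $[\omega_a']$ for $a=1,2$.\qed
\end{cor}

The proof also gives the following real counterpart of irreducibility for loci of Jacobians that contain an abelian surface.

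\begin{thm}\label{thm:real}
Let $g\ge3$.
For almost every four-dimensional symplectic subspace $V\subset H_\R$, the curves $X\in\cT$ for which $V$ is a Hodge substructure of $H^1(X,\R)$ form a connected complex manifold of dimension $g+1$.
\end{thm}

\begin{rem}
Our method does not describe the exceptional null set.
In contrast with \cite{CDF}, we therefore do not classify the closures of all leaves.
\end{rem}

\subsection{Related works}
Homogeneous dynamics was introduced into the study of periods by Kapovich \cite{Ka}.
For one form, ergodicity of the isoperiodic foliation was proved in \cite{Mc14,CDF,Ham}; see \cite{Wi,CW} for strata.
D\'eev \cite{De} studied the differentials and the images of the period maps of pairs and triples, and we use his observation that the periods of a general triple are local coordinates.
Zahariuc \cite{Za} determined the components of the Severi varieties of a general abelian surface in the primitive class.
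The periods occurring there form a null subset of $\mathcal P$.

The induction in Sections \ref{sec:tails} and \ref{sec:proof}, through boundary strata indexed by symplectic sublattices, follows the scheme of \cite{CDF}.
Section \ref{sec:dense} adapts the arguments of Hopf and Mautner to flows with singularities, in the tradition of Sinai (cf.\ \cite{LW}).
The integral identity of Section \ref{sec:deform} is a weighted form of Siu's Bochner formula \cite{Siu}.
The idea of separating the fibers of a K\"ahler manifold by pluriharmonic functions is found in \cite{Gr,NR}; see also Simpson's Lefschetz theorem for the leaves of a one-form \cite{Sim}.

\subsection{Notation}
For a real symplectic space $V$, the Siegel space $\fh(V)$ is the set of complex structures $J$ for which $\la x,Jy\ra$ is symmetric and positive definite.
We put $\fh_2=\fh(\R^4)$.
The standard complex structure of $\R^{2k}$ is $J_0$, and $J_X\in\fh(H_\R)$ is the Hodge star operator of $X$.
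If $P$ is a symplectic subspace, $\pi_P$ is the projection onto $P$ along $P^\perp$.
A \emph{hyperbolic pair} is a pair of vectors with $\la a,b\ra=1$.
A \emph{hyperbolic plane} is a sublattice of $H$ spanned by such a pair.

We write $\Gamma\subset\Sp(H)$ for the principal congruence subgroup of level three.
It acts freely on $\cT$ and on $\fh(H_\R)$.
The letter $C$ denotes constants that may change from line to line.
We use Moore's theorem \cite{Mo} in the following form: in a unitary representation of $\Sp(2m,\R)$, a vector fixed by a non-compact closed subgroup is fixed by the whole group.

\section{Period maps of frames}\label{sec:frames}

This section rewrites isoperiodic sets in real terms and settles genus two and three.

\begin{defin}
Let $\Omega_k=\Omega_k(H)$ be the space of linear symplectic embeddings $\iota\colon\R^{2k}\to H_\R$, which we call \emph{frames}.
Put
\[
Y_k=\{(X,\iota)\in\cT\times\Omega_k\mid J_X\iota=\iota J_0\},
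\]
and let $\per\colon Y_k\to\Omega_k$ be the projection.
A point of $Y_k$ is \emph{regular} if $\per$ is a submersion there.
A \emph{leaf} is a connected component of a fiber of $\per$ in the regular locus.
\end{defin}

The space $Y_k$ is the bundle of orthonormal $k$-tuples of holomorphic one-forms.
The group $\Sp(H_\R)$ acts transitively on $\Omega_k$ from the left, and $\Sp(2k,\R)$ acts from the right.
Both preserve a volume form $d\iota$.

Let $W\subset H^0(K_X)$ be the span of the $k$ forms.
The differential of the period matrix is dual to multiplication of one-forms.
Hence $(X,\iota)$ is regular if and only if the map
\begin{equation}\label{eq:mult}
W\cdot H^0(K_X)\longrightarrow H^0(K_X^2)=T_X^*\cT
\end{equation}
is injective, where the source is regarded as a subspace of $\Sym^2H^0(K_X)$.
For $k=2$ the source has dimension $2g-1$, and \eqref{eq:mult} is injective when $W$ has no base point.
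For $k=3$ it has dimension $3g-3$, and \eqref{eq:mult} is bijective for a general triple on a non-hyperelliptic curve, by Noether's theorem.
See \cite[III.11.20]{FK} and \cite[Section 2]{De}.

\begin{rem}
A pair imposes $2g-1$ conditions and not $2g$, because the relation $\la w_1,w_2\ra=0$ kills the one-dimensional obstruction space.
For a curve in an abelian surface, this is semiregularity in the sense of \cite{KS}.
\end{rem}

For $\iota\in\Omega_2$ and $J\in\fh_2$ put
\[
\cT(\iota,J)=\{X\in\cT\mid J_X\iota=\iota J\},\qquad \cT(\iota)=\cT(\iota,J_0).
\]
After orthonormalizing $w$, the sets $\cT_w$ are the sets $\cT(\iota)$.
For $h\in\Sp(4,\R)$ we have $\cT(\iota,hJ_0h^{-1})=\cT(\iota h)$, and this defines the regular points of $\cT(\iota,J)$.
It also shows that a property of $\cT(\iota)$ holds for almost every $\iota$ if and only if it holds for $\cT(\iota,J)$ for almost every $(\iota,J)$.
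In that case it holds for each fixed $J$ and almost every $\iota$.
We use this without further comment.

Let $p\colon H_\R\to\R^4$ be the symplectic adjoint of $\iota$.
The equation $J_X\iota=\iota J$ is equivalent to $pJ_X=Jp$.

\begin{lem}\label{lem:nonempty}
Let $g\ge2$.
For almost every $\iota$, the set $\cT(\iota)$ is non-empty and consists of regular points.
If $g\le3$, it is also connected.
\end{lem}
\begin{proof}
Regularity follows from Sard's theorem.
For $g=2$ the period map identifies $\cT$ with the complement of countably many divisors in $\fh(H_\R)$, so almost every $\cT(\iota)$ is a point.
For $g\ge3$ the stabilizer $\Sp(2g-4,\R)$ of a frame is non-compact, so $\Gamma$ acts ergodically on $\Omega_2$.
The image of the regular locus is open and invariant, hence has full measure.

Let $g=3$.
The period map identifies $\cT/\{\pm1\}$ with the locus of indecomposable abelian threefolds, and $-1$ fixes the hyperelliptic curves.
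The complex structures $J'$ with $J'\iota=\iota J_0$ form a disc.
If this disc contains a decomposable point, then $p(U_\R)$ is $J_0$-invariant for some hyperbolic plane $U$.
Such $\iota$ form a null set.
The tangent lines of these discs at a given point span the tangent space of $\fh(H_\R)$, so some disc meets the hyperelliptic divisor transversally.
This is an open condition, so by ergodicity it holds for almost every disc.
Thus, for almost every $\iota$, the quotient $\cT(\iota)/\{\pm1\}$ is connected and $-1$ has a fixed point in $\cT(\iota)$.
Hence $\cT(\iota)$ is connected.
\end{proof}

\section{Density of general leaves}\label{sec:dense}

Assume $g\ge3$.
The following statement replaces the surgeries available for one form.

\begin{prop}\label{prop:ergodic}
A measurable $\Gamma$-invariant function on the regular locus of $Y_2$ which is constant on leaves is constant almost everywhere.
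\end{prop}

A null union of leaves has null image in $\Omega_2$, as one sees in submersion charts.
This gives the next statement.

\begin{cor}\label{cor:dense}
Let $O\subset Y_2$ be non-empty, open and $\Gamma$-invariant.
For almost every $\iota$, every component of $\cT(\iota)\times\{\iota\}$ meets $O$.\qed
\end{cor}

To prove the proposition we add a third form, so that $\Sp(6,\R)$ acts locally.
Mautner's argument does not apply as it stands, since the period map is ramified and not proper.
We show that its error at scale $\eps$ is $o(\eps)$.

\subsection{The local action}
Choose a smooth quasi-projective variety containing $\Gamma\backslash\cT$ as a dense open subset, on which the period map to $\Gamma\backslash\fh(H_\R)$ extends to a proper morphism.
Let $\overline\cT\supset\cT$ be its induced $\Gamma$-cover, and let $\overline Y\supset Y_3$ be the bundle of orthonormal triples over $\overline\cT$.
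Let $Y^\circ$ be the regular locus of $Y_3$, and put $R=\overline Y\setminus Y^\circ$.
After division by $\mathrm U(3)$, the map $\per\colon\overline Y\to\Omega_3$ becomes a holomorphic map between complex manifolds of equal dimension.
The set $R$ becomes a proper analytic subset with finitely many components modulo $\Gamma$.

Since $\per$ is a local diffeomorphism on $Y^\circ$, the right action of $\Sp(6,\R)$ lifts to a local action there.
It preserves the measure $\mu=\per^*d\iota$, which we also regard as a measure on $\Gamma\backslash Y^\circ$.
Write $\R^6=\R^4\oplus\R e_3\oplus\R e_3'$, and let $\pr\colon\Omega_3\to\Omega_2$ be restriction to $\R^4$.
Let $a_t$ fix $\R^4$ and multiply $e_3$ and $e_3'$ by $e^t$ and $e^{-t}$.
Fix $0\ne v\in\R^4$ and put
\[
u_s(x)=x+s\la x,v\ra e_3+s\la x,e_3\ra v.
\]
Then
\begin{equation}\label{eq:comm}
u_sa_t=a_tu_{se^{-t}},\qquad \pr(\iota a_t)=\pr(\iota).
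\end{equation}
Let $S$ be the two-dimensional group of all $u_sa_t$.

\subsection{Estimates in the cusp}
Let $\mathfrak F$ be Siegel's fundamental set.
For $\tau\in\mathfrak F$ put $y_a=\operatorname{Im}\tau_{aa}$.
Then $\sqrt3/2\le y_1\le\dots\le y_g$, the real part of $\tau$ is bounded, and $|\operatorname{Im}\tau_{ab}|\le y_a$.
Moreover, $\operatorname{Im}\tau$ is uniformly comparable to $\operatorname{diag}(y_a)$ as a quadratic form; see \cite[Section 3]{PS}.
For integers $0\le j_1\le\dots\le j_g$, define $\mathfrak F_j\subset\mathfrak F$ by $2^{j_a-1}\le y_a\le2^{j_a}$.
Fix representatives $\gamma_i$ of $\Gamma\backslash\Sp(H)$.

\begin{defin}
A \emph{tile} is the part of $\overline Y$ lying over one of the sets $\gamma_i\mathfrak F_j$.
\end{defin}

Tiles are compact, and their $\Gamma$-translates cover $\overline Y$.

\begin{lem}\label{lem:volume}
For every compact $B\subset S$, we have $\sum_T\vol(\per(T)B)<\infty$, where $T$ runs over the tiles.
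\end{lem}
\begin{proof}
We may assume that $B$ is semialgebraic and $\gamma_i=1$.
Let $T$ lie over $\mathfrak F_j$.
Put $j_0=0$ and $\delta=2^{-j_g/(2g)}$, and choose $l$ with $j_l-j_{l-1}\ge j_g/g$.
A diagonal element $d\in\Sp(H_\R)$ sends $\tau\in\mathfrak F_j$ to
\[
\tau'=\bigl(2^{-(j_a+j_b)/2}\tau_{ab}\bigr),
\]
which lies in a compact set independent of $j$.
By the inequalities above, $\tau'$ is within $C\delta$ of a block diagonal matrix $\tau''$ whose block with indices $\ge l$ is purely imaginary.

Let $E\in\mathfrak{sp}(H_\R)$ be diagonal, with eigenvalues $(1,-1)$ on the coordinate pairs of index $\ge l$ and zero on the others.
The complex structure of $\tau''$ anticommutes with $E$.
For $\xi\in\mathfrak u(3)$, let $\iota_*\xi$ act as $\xi$ on the image of $\iota$ and as zero on its orthogonal complement.
If $\iota$ is unitary for $\tau''$, then $\iota_*\xi$ commutes with that complex structure.
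Hence $\iota$ lies in
\[
\Theta_l=\{\iota\in\Omega_3\mid \tr(E\,\iota_*\xi)=0\text{ for all }\xi\in\mathfrak u(3)\}.
\]

We claim that $\Theta_l$ has codimension at least three.
Differentiate its equations along $\mathfrak{sp}(H_\R)$.
Their rank at $\iota$ is the codimension of the subalgebra $\{\xi\mid[\iota_*\xi,E]=0\}$.
If this is at most two, the subalgebra contains $\mathfrak{su}(3)$.
Then $E$ preserves the image of $\iota$ and acts there by a complex scalar.
The scalar is real because $E$ has real eigenvalues, and it is zero because $E\in\mathfrak{sp}(H_\R)$.
Frames with image in $\ker E$ have codimension at least twelve, so the claim holds.

It follows that $d\per(T)B$ lies within $C\delta$ of $(\Theta_l\cap K)B$, for a fixed compact semialgebraic set $K$.
The latter set is semialgebraic of positive codimension, so its $C\delta$-neighborhood has volume $O(\delta)$ \cite[Chapter 5]{YC}.
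Finally, $\sum_j2^{-j_g/(2g)}<\infty$.
\end{proof}

The projection to $\Gamma\backslash\fh(H_\R)$ is definable in the o-minimal structure $\R_{\mathrm{an,exp}}$ on a neighborhood of $\bigcup_i\gamma_i\mathfrak F$ \cite{PS,KUY}.
Therefore the sets $T\cap Y^\circ$ and $T\cap R$, together with the map $\per$, belong to definable families.
The members of a definable family have cell decompositions with a bounded number of cells \cite[Chapter 3]{vdD}.

Let $b\colon[0,1]^2\to S$ be real analytic, with $b(0,0)=1$.
Consider the points $y\in Y^\circ$ for which the path $s\mapsto\per(y)b(0,s)$ lifts to $Y^\circ$ starting at $y$.
This lift extends to a lift of $\per(y)b(t,s)$ on a maximal set $[0,t(y))\times[0,1]$.
Let $Q(y)\subset Y^\circ$ be its image.

\begin{lem}\label{lem:escape}
For almost every such $y$, the set $Q(y)$ is relatively compact in $\overline Y$.
Moreover, $\mu(\Gamma\backslash Y^\circ)<\infty$.
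\end{lem}
\begin{proof}
Fix $\iota$ and a tile $T$.
Decompose the set
\[
\{(t,s,y')\in[0,1]^2\times(T\cap Y^\circ)\mid\per(y')=\iota b(t,s)\}
\]
into at most $N$ cells, with $t$ as the first coordinate.
Here $N$ does not depend on $\iota$ or $T$.
The part of a cell where $t<c$ is connected for every $c$.

The graph of the lift belonging to $y\in\per^{-1}(\iota)$ is open and closed among the solutions of $\per(y')=\iota b(t,s)$ with $y'\in Y^\circ$ and $t<t(y)$.
The graphs of distinct $y$ are disjoint.
Suppose that a cell meets the graphs of $y_1$ and $y_2$, where $t(y_1)\le t(y_2)$.
Its part with $t<t(y_2)$ lies in the second graph and meets the first, so $y_1=y_2$.
Thus at most $N$ points $y$ over $\iota$ have $Q(y)\cap T\ne\emptyset$, and
\[
\mu\{y\in Y^\circ\mid Q(y)\cap T\neq\emptyset\}\le N\vol\bigl(\per(T)\,b([0,1]^2)^{-1}\bigr).
\]
Summing over $T$ and using Lemma \ref{lem:volume}, we see that the number of translates of tiles met by $Q(y)$ is integrable over $\Gamma\backslash Y^\circ$.
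This gives the first assertion, and the case $b=1$ gives the second.
\end{proof}

Take $b$ independent of $s$.
By the lemma, almost every incomplete trajectory of $a_t$ or $u_s$ accumulates at a point of $R$.
As $R$ has real codimension at least two, such trajectories fill a null set.
Hence $a_t$ and $u_s$ define measure-preserving flows almost everywhere on $\Gamma\backslash Y^\circ$.

\subsection{Proof of Proposition \ref{prop:ergodic}}
We may assume that the function takes the values $0$ and $1$.
Let $f$ be its pullback to $Y^\circ$.
It is locally a function of $\pr\circ\per$, and so it is invariant under $a_t$.

Call $r\in R$ \emph{good} if $R$ is smooth of real codimension two at $r$ and $d\per(T_rR)$ is complementary to the tangent plane of the $S$-orbit.
Let $R^*$ be the set of good points.
By Sard's theorem, $\per(R\setminus R^*)S$ is null.
We record three facts about $R^*$.

First, near a good point and modulo $\mathrm U(3)$, the map $\per$ immerses $R$ and is a local isomorphism off $R$.
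So it has the form $(z,x)\mapsto(z^m,x)$ with $R=\{z=0\}$.
The exponents $m$ are bounded.

Second, contracting $d\iota$ with the generators of $a_t$ and $u_s$ gives a measure $\nu$ on $\Gamma\backslash R^*$.
The map
\[
(r,t,s)\longmapsto\per(r)(u_sa_t)^{-1},\qquad r\in R^*,\quad t,s\in[0,1],
\]
is a local diffeomorphism, and the pullback of $d\iota$ is comparable to $d\nu\,dt\,ds$.
For $r$ in a tile, its fibers consist of isolated points of sets in a definable family, so their size is bounded.
By Lemma \ref{lem:volume}, $\nu$ is finite.

Third, $\pr\circ\per$ is a submersion on $R^*$.
Indeed, modulo $\mathrm U(3)$, the space $d\per(T_rR)$ is a complex hyperplane not containing the direction of $a_t$.
The complex line spanned by that direction is tangent to the orbit of the group $\mathrm{SL}_2(\R)$ acting on $e_3,e_3'$, and $\pr$ is constant on this orbit.
It follows that $R$ has real codimension two in the local fibers of $\pr\circ\per$ and does not disconnect them.
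So near $r$ we have $f=F\circ\pr\circ\per$ for a measurable function $F$.
For $|s|$ smaller than a locally uniform bound $\eps(r)>0$, put
\[
F_s(r)=F\bigl(\pr(\per(r)u_s)\bigr).
\]
The maps $r\mapsto\pr(\per(r)u_s)$ form a smooth family of submersions.
Approximating $F$ by continuous functions, we find that $F_s\to F_0$ locally in $L^1(\nu)$ as $s\to0$.

Now put
\[
D(\eps)=\mu\{y\in\Gamma\backslash Y^\circ\mid f(y)\ne f(yu_\eps)\}.
\]
Given $y$, try to lift the rectangle $\per(y)u_sa_t$, where $0\le t\le1$ and $0\le s\le\eps$.
If it lifts to $Y^\circ$, then $f(y)=f(ya_1)$ and $f(yu_\eps)=f(ya_1u_{\eps/e})$ by \eqref{eq:comm}.

Otherwise, by Lemma \ref{lem:escape} and for almost every such $y$, the partial lift accumulates at a good point $r$ for some parameters $(t_0,s_0)$.
By the local form of $\per$, at most $m$ points $y$ give the same triple $(r,t_0,s_0)$.
We may choose $\eps(r)$ so small that, if $\eps<\eps(r)$, the whole lifted segment stays in the chart at $r$ just before time $t_0$.
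In that case
\[
f(y)=F_{s'}(r),\qquad f(yu_\eps)=F_{s''}(r),
\]
where $s'=-s_0e^{-t_0}$ and $s''=(\eps-s_0)e^{-t_0}$.
The area formula gives
\[
D(\eps)\le D(\eps/e)+C\int_0^1\!\!\int_0^\eps\nu\{r\mid\eps(r)\le\eps\text{ or }F_{s'}(r)\ne F_{s''}(r)\}\,ds_0\,dt_0.
\]
The last term is $o(\eps)$.
Since $D(\eps)\to0$ as $\eps\to0$, iteration gives $D(\eps)=o(\eps)$.
But $D$ is subadditive, so $D=0$.

Thus $f$, as a distribution, is annihilated by the generator of $u_s$ for every $v$, and by the Lie algebra $\mathfrak{sl}_2$ of the third pair.
These generate $\mathfrak{sp}(6,\R)$.
It is also annihilated by all variations of $\iota(e_3)$ and $\iota(e_3')$ in the directions orthogonal to $\iota(\R^6)$.
The translates of these variations by small elements of $\Sp(6,\R)$, together with $\mathfrak{sp}(6,\R)$, span the tangent space of $\Omega_3$.
Hence $df=0$ on the connected manifold $Y^\circ$.\qed

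\section{Deformation of the complex structure of the target}\label{sec:deform}

We keep the assumption $g\ge3$ and let $J$ vary.

\begin{defin}
Let $\cL(\iota)$ be the set of pairs $(X,J)$ such that $X$ is a regular point of $\cT(\iota,J)$.
It is a complex manifold of dimension $g+1$, and $\cL(\iota)\to\fh_2$ is a submersion.
\end{defin}

\begin{prop}\label{prop:persist}
For almost every $\iota$, the map $\cL(\iota)\to\fh_2$ is surjective.
For almost every $(\iota,J)$, distinct components of $\cT(\iota,J)$ lie in distinct components of $\cL(\iota)$.
\end{prop}

\subsection{Outline of the proof}
A path of regular points in one fiber moves to all nearby fibers.
The danger is that, as $J$ approaches some value, all paths between two given points run off to infinity.
To exclude this, we restrict to a disc in $\fh_2$ and construct a harmonic function on the total space with a logarithmic pole along just one component of the central fiber.
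We then show that this function is constant on the components of the other fibers, so that it keeps them apart.
The integration by parts is impossible on a single total space.
It becomes possible when we integrate over all $\iota$ and divide by $\Gamma$, because the resulting volume is finite.

\subsection{Uniform local structure}
By \cite{Mc00}, Teichm\"uller space has a K\"ahler form $\omega_0$ which is invariant under the mapping class group, complete, of finite covolume, and comparable to the Teichm\"uller metric.
The latter is the Kobayashi metric \cite{Ro}.
Hence the map to Siegel space is Lipschitz for $\omega_0$.
The Bers embedding gives, around every point, a holomorphic chart by the unit ball in which $\omega_0$ is uniformly comparable to the Euclidean metric.

The bundle $Y_2$ is pulled back from a homogeneous bundle over $\fh(H_\R)$ with compact fiber.
We give it the sum of $\omega_0$ and the pullback of an invariant metric.
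Then $\Gamma\backslash Y_2$ has finite volume, and $\per^*d\iota$ is a bounded form.
Let $\mu_2$ be the measure $\omega_0^{g-2}\wedge\per^*d\iota$ on $\Gamma\backslash Y_2$.

\begin{lem}\label{lem:lambda}
There is a continuous $\Gamma$-invariant function $\lambda\ge0$ on $Y_2$, positive exactly on the regular locus, with the following properties.
\begin{enumerate}
\item It is smooth with bounded gradient where it is positive, and $\int\lambda^{-2}d\mu_2<\infty$.
\item Fix $C_0>0$, and let $\eps$ be sufficiently small.
Suppose that $\lambda(X,\iota)\ge\eps^{1/3}/2$ and $\operatorname{dist}(J,J_0)\le C_0\eps$.
Then $\cT(\iota,J)$ has a point within $C\eps^{2/3}$ of $X$, and only one of its components comes within $\eps^{1/2}$ of $X$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\kappa\colon T_X\cT\to\C^{2g-1}$ be the transpose of \eqref{eq:mult}, and let $\lambda_0$ be the smallest of its $2g-1$ singular values for $\omega_0$ and the Hodge metric.
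The density of $\mu_2$ is comparable to $\det(\kappa\kappa^*)$, which is at most $C\lambda_0^2$ since $\kappa$ is bounded.
Therefore $\int\lambda_0^{-2}d\mu_2<\infty$.

Use a uniform chart at $X$ and the bounded realization of Siegel space centered at $J_X$.
There $\cT(\iota,J)$ is given by an equation $\Psi=\zeta(J)$.
The map $\Psi$ is formed by the $2g-1$ distinct entries in the first two rows of the period matrix.
It is holomorphic and uniformly bounded, with $\Psi(0)=0$ and $d\Psi(0)=\kappa$.
Also $|\zeta(J)|\le C\operatorname{dist}(J,J_0)$.
Cauchy's estimates give
\[
\lambda_0(y)\le C\bigl(\lambda_0(y')+\operatorname{dist}(y,y')\bigr)\qquad(y,y'\in Y_2).
\]
So $\lambda_0$ is comparable to the Lipschitz function $y\mapsto\inf_{y'}\bigl(\lambda_0(y')+\operatorname{dist}(y,y')\bigr)$.
We obtain $\lambda$ by smoothing this function where it is positive.

Under the hypotheses of (2), we have $|\zeta(J)|\ll\lambda^2$.
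By the implicit function theorem, the set $\Psi^{-1}(\zeta(J))$ meets a box of size $\lambda/C$ in a graph over a ball, and this graph passes within $C\eps/\lambda$ of the center.
Since $\eps/\lambda\le2\eps^{2/3}$ and $\eps^{1/2}\ll\lambda$, this proves (2).
\end{proof}

\subsection{Integration along the leaves}
Let $\Delta$ be the unit disc, and let $j$ be a holomorphic map from a neighborhood of $\overline\Delta$ to $\fh_2$.
We may assume that $j(0)=J_0$.
Choose a smooth family $h_t\in\Sp(4,\R)$ with $j(t)=h_tJ_0h_t^{-1}$.
Put
\[
\cZ=\{(\iota,X,t)\mid t\in\Delta,\ X\in\cT(\iota,j(t))\}.
\]
The map $(\iota,X,t)\mapsto((X,\iota h_t),t)$ identifies $\cZ$ with $Y_2\times\Delta$, and we regard $\lambda$ as a function on $\cZ$.
For almost every $\iota$, the fiber $\cZ_\iota$ is a closed complex submanifold of $\cT\times\Delta$ of dimension $n=g-1\ge2$, and $\cT(\iota)$ consists of regular points.
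We consider only such $\iota$.

Give $\cZ_\iota$ the complete K\"ahler form $\omega=\omega_0+\omega_\Delta$, where $\omega_\Delta$ is the Poincar\'e form.
Let $dA$ be the Euclidean area form of $\Delta$.
For a measurable $\Gamma$-invariant family $\eta$ of top degree forms on the $\cZ_\iota$, we abbreviate
\[
\int\eta=\int_{\Gamma\backslash\cZ}\eta\wedge d\iota.
\]
By the previous subsection,
\begin{equation}\label{eq:finite}
\int(\omega_0+dA)^n<\infty.
\end{equation}

\begin{lem}\label{lem:stokes}
Let $\eta$ be a measurable $\Gamma$-invariant family of smooth $(2n-1)$-forms.
If $|\eta|\omega^n$ and $d\eta$ are integrable, then $\int d\eta=0$.
\end{lem}
\begin{proof}
Suppose first that the support of $\eta$ is compact modulo $\Gamma$.
Choose $\theta\in C_c^\infty(\cT)$ with $\sum_\gamma\theta\circ\gamma=1$ near this support.
Stokes' theorem on each $\cZ_\iota$ gives
\[
\int d\eta=\int_{\cZ}\theta\,d\eta\wedge d\iota=-\int_{\cZ}d\theta\wedge\eta\wedge d\iota,
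\]
which vanishes because $\sum_\gamma d(\theta\circ\gamma)=0$ on the support.
By completeness, there are $\Gamma$-invariant cutoff functions which have compact support modulo $\Gamma$, tend to $1$, and have gradients tending uniformly to $0$.
Multiplying $\eta$ by them gives the general case.
\end{proof}

\subsection{Separation of components over a disc}

\begin{lem}\label{lem:disc}
Fix $j$ as above.
For almost every $\iota$ the following holds.
Let $X(t)$ and $X'(t)$ be regular points of $\cT(\iota,j(t))$ depending continuously on $t\in\Delta$.
If they lie in different components for $t=0$, then they do so for almost every $t$.
\end{lem}
\begin{proof}
Normalize $dd^c$ so that $dd^c\log|t|$ is the unit mass at $0$, and put $G=-\log|t|$.
Fix a smooth radial probability measure with compact support in $\Delta$, and let $\rho$ be its image under $t\mapsto\eps t$.
We regard $\rho$ as a $(1,1)$-form.
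Its Green potential $G_\eps$ satisfies
\[
dd^cG_\eps=-\rho,\qquad 0\le G_\eps\le G,\qquad G_\eps\le|\log\eps|+C.
\]

\emph{Step 1: the sources.}
Choose a smooth function $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/3,\infty)$.
Consider a point of $\cZ_\iota$ with $|t|<\eps$ and $\lambda>\eps^{1/3}/2$.
Lemma \ref{lem:lambda}(2) assigns to it a nearby component of $\cT(\iota)$, and the assignment is locally constant.
For a component $c$ of $\cT(\iota)$, define $f^c$ on $\{|t|<\eps\}$ as $\chi(\log\lambda/\log\eps)$ at the points to which $c$ is assigned, and as zero elsewhere.
The functions $f^c$ are smooth and have disjoint supports.
By Lemma \ref{lem:lambda}(1),
\begin{equation}\label{eq:small}
\begin{split}
e_\eps&:=\int\sum_c\rho\wedge df^c\wedge d^cf^c\wedge\omega^{n-2}\\
&\le\frac{C}{\log^2\eps}\int_{\lambda\le\eps^{1/4}}\lambda^{-2}d\mu_2=o\Bigl(\frac1{\log^2\eps}\Bigr).
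\end{split}
\end{equation}

\emph{Step 2: the potentials.}
Let $u^c=u^c_\eps$ be the minimal non-negative solution on $\cZ_\iota$ of
\begin{equation}\label{eq:poisson}
(dd^cu^c+f^c\rho)\wedge\omega^{n-1}=0.
\end{equation}
It is the increasing limit of the solutions with zero boundary values on an exhaustion of $\cZ_\iota$.
The limit exists because $\sum_cf^c\le1$, so that the maximum principle gives
\[
\sum_cu^c\le G_\eps.
\]
The construction is measurable in $\iota$ and equivariant under $\Gamma$.
From now on we omit $c$, and every quadratic expression in $u$ and $f$ is summed over $c$.
Such expressions are $\Gamma$-invariant.

Since $G_\eps^2\omega_\Delta\le C_\eps\,dA$, both $u$ and its Laplacian $\Delta u$ are square integrable by \eqref{eq:finite}.
On a K\"ahler manifold, integration by parts against a compactly supported function $\theta$ gives
\[
\begin{split}
\|\theta\,du\|^2&\le C\bigl(\|\theta u\|^2+\|u\,d\theta\|^2+\|\theta\Delta u\|^2\bigr),\\
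\|\theta\,dd^cu\|^2&\le C\bigl(\|\,|d\theta|\,du\|^2+\|\theta\Delta u\|^2\bigr),
\end{split}
\]
where $C$ depends only on $n$.
Applied on each $\cZ_\iota$, these inequalities show that $du$ and $dd^cu$ are locally square integrable on $\cZ$.
By Lemma \ref{lem:stokes}, they then hold on $\Gamma\backslash\cZ$ for the invariant cutoff functions.
Hence $du$ and $dd^cu$ are square integrable on $\Gamma\backslash\cZ$.

\emph{Step 3: the Bochner identity.}
By \eqref{eq:poisson}, the real $(1,1)$-form $\beta=dd^cu+f\rho$ is primitive.
The Hodge--Riemann relation and $\rho\wedge\rho=0$ give
\[
0\ge\beta^2\wedge\omega^{n-2}=\bigl((dd^cu)^2+2f\rho\wedge dd^cu\bigr)\wedge\omega^{n-2}.
\]
Multiply this by $\psi=G_\eps+1-|t|^2$ and integrate.
For fixed $\eps$, the quantities $\psi$, $d\psi$, $dd^c\psi$ and $\rho\wedge df$ are bounded for $\omega$.
So Step 2 and Lemma \ref{lem:stokes} justify the following integrations by parts, where we use $d\psi\wedge\rho=0$:
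\[
\begin{split}
\int\psi\,(dd^cu)^2\wedge\omega^{n-2}&=-\int dd^c\psi\wedge du\wedge d^cu\wedge\omega^{n-2},\\
\int\psi f\rho\wedge dd^cu\wedge\omega^{n-2}&=-\int\psi\,\rho\wedge df\wedge d^cu\wedge\omega^{n-2}.
\end{split}
\]
We have $-dd^c\psi=\rho+dd^c|t|^2$.
Put
\[
I=\int\rho\wedge du\wedge d^cu\wedge\omega^{n-2},\qquad
I'=\int dd^c|t|^2\wedge du\wedge d^cu\wedge\omega^{n-2}.
\]
By the Cauchy--Schwarz inequality,
\[
I+I'\le2(\max\psi)\sqrt{e_\eps I}\le I+(\max\psi)^2e_\eps.
\]
Since $\max\psi=O(|\log\eps|)$, the estimate \eqref{eq:small} shows that $I'\to0$ as $\eps\to0$.

\emph{Step 4: the limit.}
Choose a sequence $\eps\to0$ along which $I'$ is summable.
For almost every $\iota$, the integrand of $I'$ then tends to zero locally in $L^1$ on $\cZ_\iota$.
Fix such an $\iota$, and let $c$ be the component containing $X(0)$.
The functions $u^c_\eps$ lie between $0$ and $G$ and are harmonic where $|t|>\eps$.
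A subsequence converges, with all derivatives and locally on $\{t\ne0\}$, to a harmonic function $u_0$.
Its differential vanishes along the smooth parts of the fibers of $t$.
Therefore $u_0$ is constant on each component of almost every fiber.
Near a regular point it is a harmonic function of $t$.

On a fixed neighborhood of $X(0)$, the function $u_\eps^c-G_\eps$ is harmonic for small $\eps$, because $f^c=1$ on the support of $\rho$ there.
On a fixed neighborhood of $X'(0)$, the function $u^c_\eps$ is harmonic, because $f^c=0$ there.
Both are dominated by the locally integrable function $G$, so they are locally bounded uniformly in $\eps$.
Consequently
\[
t\longmapsto u_0(X(t),t)-u_0(X'(t),t)
\]
is harmonic on $\Delta\setminus\{0\}$ and equals $-\log|t|+O(1)$ near $0$.
It is non-zero for almost every $t$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:persist}}
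Using submersion charts, choose countably many continuous maps $X_i(\iota,J)$ on open subsets of $\Omega_2\times\fh_2$, whose values are regular points of $\cT(\iota,J)$.
We choose them so that every regular point can be joined to some $X_i(\iota,J)$ by a path of regular points of its fiber.

Apply Lemma \ref{lem:disc} to two of these maps and to all small affine discs in a coordinate chart of $\fh_2$.
By Fubini's theorem, for almost every $(\iota,J,J')$ with $J'$ near $J$, separation over $J$ implies separation over $J'$.
Hence almost every $\iota$ has the following property:
\begin{equation}\label{eq:dichotomy}
\parbox{0.8\textwidth}{two continuous sections of $\cL(\iota)$ over a connected open subset of $\fh_2$ lie in the same component of $\cT(\iota,J)$ either for almost every $J$ or for almost no $J$.}
\end{equation}
For such $\iota$, identify two germs of sections if the first alternative holds.
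Let $\cR(\iota)\to\fh_2$ be the \'etale space of these classes of germs.
By \eqref{eq:dichotomy} it is a Hausdorff manifold, and we give it the metric pulled back from $\fh_2$.
There is a continuous map $\cL(\iota)\to\cR(\iota)$ which is constant along paths in fibers.

For a regular point $(X,\iota)$, let $r(X,\iota)\in(0,\infty]$ be the radius of the largest ball about $J_0$ over which $\cR(\iota)$ has a section through the class of $(X,J_0)$.
A section over a closed ball is given by finitely many $X_i$ which are equivalent on the overlaps, so $r$ is measurable.
It is $\Gamma$-invariant and constant on leaves.
By Proposition \ref{prop:ergodic}, it equals a constant $r_0>0$ almost everywhere.

Now use the action of $\Sp(4,\R)$.
For almost every $\iota$, a dense set of points of $\cR(\iota)$ are centers of sections over balls of radius $r_0$.
Hence every component of $\cR(\iota)$ is complete, and so covers $\fh_2$.
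As $\fh_2$ is simply connected, every component maps to it isomorphically.
By Lemma \ref{lem:nonempty} there is at least one component, so $\cL(\iota)\to\fh_2$ is surjective.

Finally, suppose that $X_i(\iota,J)$ and $X_{i'}(\iota,J)$ lie in the same component of $\cL(\iota)$.
Then they have the same image in $\cR(\iota)$.
Outside a null set of $J$, this means that they lie in the same component of $\cT(\iota,J)$.
There are only countably many pairs $(i,i')$, so the proposition follows.\qed

\section{Curves with elliptic tails}\label{sec:tails}

Let $g\ge4$, and assume that almost every $\cT(\iota)$ is connected in each genus from $2$ to $g-1$.
We label the components of $\cL(\iota)$ by hyperbolic planes.
Discarding a null set of $\iota$, we assume that $p$ is injective on $U_\R$ for every hyperbolic plane $U$.

\begin{defin}
Let $U$ be spanned by a hyperbolic pair $(a,b)$.
Put
\[
P_U=p(U_\R),\qquad \alpha_U=\la pa,pb\ra,\qquad D_U=\{J\in\fh_2\mid JP_U=P_U\}.
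\]
We call $U$ \emph{admissible} if $0<\alpha_U<1$.
Two admissible planes $U,U'$ are \emph{linked} if they are orthogonal, $\alpha_U+\alpha_{U'}<1$, and the sets $D_U$ and $D_{U'}$ are distinct and intersect.
\end{defin}

The set $D_U$ is the zero locus of $\sigma_J(pa,pb)$, where $\sigma_J$ is a complex volume form of $(\R^4,J)$ depending holomorphically on $J$.
It is nowhere dense.
If $U$ is admissible, it is the connected smooth divisor $\fh(P_U)\times\fh(P_U^\perp)$.

Marked stable curves of compact type form a complex manifold to which the period map extends \cite{Hai}.
Let $\cT^+\supset\cT$ be the open subset of curves made of a smooth \emph{core} and at most two smooth elliptic tails.
Define $\cT^+(\iota,J)$, its regular points, and $\cL^+(\iota)$ as before.
The analytic subset $\cL^+(\iota)\setminus\cL(\iota)$ lies over $\bigcup_UD_U$, so it is nowhere dense.
Therefore $\cL(\iota)$ and $\cL^+(\iota)$ have the same components.

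Let $X$ have core $X'$ and tails $E_i$, with $H^1(E_i,\Z)=U_i$.
Suppose that the $U_i$ are admissible and $\sum\alpha_{U_i}<1$.
If $X\in\cT^+(\iota,J)$, then $J\in\bigcap D_{U_i}$, and $E_i$ is the marked elliptic curve for which $p|_{U_i}$ is complex linear.
This curve exists because $\alpha_{U_i}>0$.
For such $J$ the operator
\[
A=p\Bigl(1-\sum\pi_{U_i}\Bigr)\iota=1-\sum\alpha_{U_i}\pi_{P_{U_i}}
\]
is positive Hermitian.
Hence
\begin{equation}\label{eq:core}
\iota'=\Bigl(1-\sum\pi_{U_i}\Bigr)\iota A^{-1/2}
\end{equation}
is a frame in the orthogonal complement of the $U_i$.
The only remaining condition for $X\in\cT^+(\iota,J)$ is $X'\in\cT(\iota',J)$.
When the maps $p|_{U_i}$ are fixed, \eqref{eq:core} identifies the possible $\iota$ with the space of all frames $\iota'$.

\begin{lem}\label{lem:regular}
Let $W$ be a two-dimensional space of holomorphic one-forms on $X$.
Assume that it restricts injectively to a regular pair on $X'$, and non-trivially to each $E_i$.
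Let $x_i\in X'$ be the point where $E_i$ is attached.
If, for each $i$, the non-zero forms in $W$ that vanish on $E_i$ do not vanish at $x_i$, then $X$ is regular.
\end{lem}
\begin{proof}
Let $\omega_1,\omega_2$ be a basis of $W$.
Suppose that the symmetric tensor $\omega_1\eta_1+\omega_2\eta_2$ annihilates the differential of the period map.
Deforming $X'$, we see that it is zero on $X'$.
After subtracting a multiple of $(\omega_2,-\omega_1)$ from $(\eta_1,\eta_2)$, we may assume that $\eta_1$ and $\eta_2$ vanish on $X'$.
Let $o_i\in E_i$ be the node.
Deforming $E_i$ gives
\[
\omega_1(o_i)\eta_1(o_i)+\omega_2(o_i)\eta_2(o_i)=0.
\]
The derivative of the period matrix under smoothing of the node is a non-zero multiple of the symmetric product of the evaluations at $x_i$ and $o_i$ \cite{Ya}.
This gives
\[
\omega_1(x_i)\eta_1(o_i)+\omega_2(x_i)\eta_2(o_i)=0.
\]
The two equations are independent by hypothesis.
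So $\eta_1=\eta_2=0$.
\end{proof}

For an admissible plane $U$, let $B_U\subset\cL^+(\iota)$ be the set of points with a single tail, of lattice $U$, which satisfy the hypotheses of Lemma \ref{lem:regular}.

\begin{prop}\label{prop:labels}
For almost every $\iota$ the following hold.
\begin{enumerate}
\item For every admissible $U$, the set $B_U$ is non-empty and connected.
Let $c(U)$ be the component of $\cL^+(\iota)$ containing it.
\item Every component of $\cL^+(\iota)$ is of the form $c(U)$.
\item If $U$ and $U'$ are linked, then $c(U)=c(U')$.
\end{enumerate}
\end{prop}
\begin{proof}
There are countably many hyperbolic planes, so in (1) and (3) we may fix them.

(1) A point of $B_U$ consists of $J\in D_U$, a regular point $X'\in\cT(\iota',J)$, and a point of $X'$ outside the zeros of a non-zero one-form.
Thus $B_U\to D_U$ is open.
Apply Fubini's theorem with $p|_U$ fixed.
For almost every $\iota$, the map is surjective by Proposition \ref{prop:persist} in genus $g-1$, and almost all of its fibers are connected by the induction hypothesis.
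An open surjection onto a connected space, with connected fibers over a dense subset, has connected source.

(2) Choose $\iota_0$, an admissible $U$, and a point of $B_U$ lying over $J_0$.
Near this point, the family of the manifolds $\cL^+(\iota)$ is a product over $\Omega_2$ with connected fiber.
For $\iota$ near $\iota_0$, the set $B_U$ still meets this chart, by \eqref{eq:core} and the regularity of the core.
So there is a non-empty open set of points $(X,\iota)\in Y_2$ such that the component of $(X,J_0)$ in $\cL^+(\iota)$ meets $B_U$.
Apply Corollary \ref{cor:dense} to the union of its $\Gamma$-translates.
For almost every $(\iota,J)$, each component of $\cT(\iota,J)$ lies in some $c(U)$.
Since each component of $\cL(\iota)$ has open image in $\fh_2$, this proves (2).

(3) Fix $p|_U$ and $p|_{U'}$, and choose $J\in D_U\cap D_{U'}$.
By Lemma \ref{lem:nonempty} in genus $g-2\ge2$, for almost every frame $\iota'$ in $(U\oplus U')^\perp$ there is a regular point $X'\in\cT(\iota',J)$.
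Attach the tails $E$ and $E'$ at general points.
By Lemma \ref{lem:regular}, the result is a point of $\cL^+(\iota)$, and the curve $X'\cup E'$ is regular in genus $g-1$.
Hence $X'\cup E'$ deforms along with $J$ in $D_U$.
It is smooth when $J\in D_U\setminus D_{U'}$, and such $J$ are dense in $D_U$.
So our point is in the closure of $B_U$, and by symmetry it is in the closure of $B_{U'}$.
\end{proof}

\section{Linking the tails: Proof of Theorems \ref{thm:main} and \ref{thm:real}}\label{sec:proof}

It remains to join all admissible planes by links.
We assume $g\ge4$ until the final proofs.
Call a sublattice $\Lambda\subset H$ \emph{standard} if it is spanned by $a_1,b_1,a_2,b_2,a_3$ for some symplectic basis $(a_i,b_i)$ of $H$.

\begin{lem}\label{lem:pairs}
Let $\Lambda$ be standard.
\begin{enumerate}
\item The map $\Omega_2\to\Hom(\Lambda,\R^4)$, $\iota\mapsto p|_\Lambda$, pulls back null sets to null sets.
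\item For almost every $\iota$, the points $(px,py)$ are dense in $\R^4\times\R^4$ as $(x,y)$ runs over the hyperbolic pairs of $\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The space $\Omega_2$ is defined by prescribing $\sum_ipa_i\wedge pb_i\in\bigwedge^2\R^4$.
If $pa_3,pa_4,pb_4$ are independent, the derivative of this sum with respect to $pb_3,pa_4,pb_4$ is surjective.
So the restriction map is a submersion outside a proper real analytic subset.

(2) By (1), it suffices to prove the statement for almost every $q\in\Hom(\Lambda,\R^4)$.
We may assume that $q$ is surjective on $\Lambda_\R$ and that its kernel is spanned by a vector $k\notin\R a_3$.
Let $L\cong\Sp(4,\R)\ltimes\R^4$ be the group of automorphisms of $\Lambda_\R$ which preserve the form and fix $a_3$.
Its integral points form a lattice $L_\Z$.

The transvections $x\mapsto x+s\la x,k\ra k$ fix $q$.
They form a non-compact closed subgroup of a Levi factor $\Sp(4,\R)$.
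This subgroup acts ergodically on $L/L_\Z$.
Indeed, a fixed vector is fixed by the Levi factor by Moore's theorem, and then by $\R^4$, since every coordinate translation is contracted by a diagonal element.
By Fubini's theorem, $qL_\Z$ is dense in $qL$ for almost every $q$.

The group $L$ is transitive on real hyperbolic pairs, so it remains to see that the images of these under $q\times q$ are dense.
For $x,y\in\Lambda_\R$, the pairing $\la x+sk,y+s'k\ra$ takes the value $1$ unless $x$ and $y$ are both orthogonal to $k$.
This proves the claim.
\end{proof}

\begin{lem}\label{lem:share}
For almost every $\iota$, any two distinct admissible planes with a common primitive vector are linked to a common third plane.
\end{lem}
\begin{proof}
Let the planes $U$ and $U'$ be spanned by $(a,b)$ and $(a,b+x)$, where $0\ne x\in U^\perp$.
Complete the primitive vector in the direction of $x$ to a symplectic basis of $U^\perp$, taking it as $a_3$.
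This is possible since $g\ge4$.
Then $(U+U')^\perp$ contains a standard lattice $\Lambda$.

Any two points $J,J'\in\fh_2$ preserve a common symplectic plane $P\subset\R^4$, by the Cartan decomposition of $\Sp(4,\R)$.
If $D_U\ne D_{U'}$, take $J\in D_U\setminus D_{U'}$ and $J'\in D_{U'}\setminus D_U$.
If $D_U=D_{U'}$, take $J\in D_U$ and $J'\notin D_U$.
In both cases the divisor of complex structures preserving $P$ meets $D_U$ and $D_{U'}$ and differs from both.
By Hurwitz's theorem on zeros of holomorphic functions, this remains true for all planes near $P$.

Choose a basis $(v,v')$ of $P$ with
\[
0<\la v,v'\ra<\min(1-\alpha_U,\,1-\alpha_{U'}).
\]
By Lemma \ref{lem:pairs}, some hyperbolic pair in $\Lambda$ has image close to $(v,v')$.
Its span is linked to both $U$ and $U'$.
\end{proof}

\begin{lem}\label{lem:chain}
For almost every $\iota$, any two admissible planes are joined by a chain of admissible planes in which consecutive members have a common primitive vector.
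\end{lem}
\begin{proof}
Let $(a,a')$ be any hyperbolic pair in $H$.
Complete it to a basis $a,a',k_1,k_2,k_3$ of a standard lattice, with the $k_i$ orthogonal to $a$ and $a'$.
Almost every triple of vectors generates a dense subgroup of $\R^2$.
By Lemma \ref{lem:pairs}(1), for almost every $\iota$ this holds for the three vectors
\[
\bigl(\la pa,pk_i\ra,\la pa',pk_i\ra\bigr).
\]
Every $b=a'-a+\sum n_ik_i$ satisfies $\la a,b\ra=\la a',b\ra=1$.
We can therefore choose the integers $n_i$ so that the planes spanned by $(a,b)$ and by $(a',b)$ are both admissible.

Any two primitive vectors of $H$ are joined, up to sign, by a sequence in which consecutive terms form hyperbolic pairs.
This follows from the connectedness of the graph of non-separating simple closed curves, in which two curves are adjacent if they meet once \cite[Section 4.1]{FM}.
Choose a primitive vector in each of the given planes, and apply the previous paragraph to each step of such a sequence.
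\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:nonempty}, almost every $\cT(\iota)$ is a non-empty manifold of dimension $g-2$, and it is connected if $g\le3$.
Let $g\ge4$, and argue by induction.
By Lemmas \ref{lem:share} and \ref{lem:chain} and Proposition \ref{prop:labels}(3), all admissible planes determine the same component $c(U)$.
By Proposition \ref{prop:labels}(2), the manifolds $\cL^+(\iota)$ and $\cL(\iota)$ are connected for almost every $\iota$.
Proposition \ref{prop:persist} now shows that almost every $\cT(\iota)$ is connected.

Finally, consider the set of $\iota$ for which $\cT(\iota)$ is non-empty, regular and connected.
Its complement is the union of the following sets: the critical values of $\per$; the complement of the image of the regular locus; and, for each pair $X_i,X_{i'}$ of the local sections of Section \ref{sec:deform}, the set where their values over $J_0$ lie in different leaves.
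The first is $\sigma$-compact, the second is closed, and the others are closed subsets of open sets.
Thus our set is a $G_\delta$, and it is dense because it has full measure.
We take $\mathcal P'$ to be its inverse image under orthonormalization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $V=\iota(\R^4)$.
The locus in question is the set of all $(X,J)$ with $X\in\cT(\iota,J)$.
These sets are the fibers of a map $Y_2\times\fh_2\to\Omega_2$.
By the theorems of Sard and Fubini, almost every fiber is a manifold of dimension $g+1$ in which $\cL(\iota)$ is dense.
By Proposition \ref{prop:persist} and Theorem \ref{thm:main}, the open map $\cL(\iota)\to\fh_2$ is surjective and almost all of its fibers are connected.
Hence $\cL(\iota)$ and its closure are connected.
\end{proof}

\begin{thebibliography}{KUY}
\bibitem[CDF]{CDF} G. Calsamiglia, B. Deroin and S. Francaviglia, \emph{A transfer principle: from periods to isoperiodic foliations}, Geom. Funct. Anal. \textbf{33} (2023), 57--169.
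\bibitem[CW]{CW} J. Chaika and B. Weiss, \emph{On the ergodic theory of the real Rel foliation}, arXiv:2301.02483.
\bibitem[De]{De} R. N. D\'eev, \emph{Haupt--Kapovich theorem revisited}, arXiv:2010.15359.
\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem[FK]{FK} H. Farkas and I. Kra, \emph{Riemann surfaces}, Graduate Texts in Mathematics 71, Springer.
\bibitem[Gr]{Gr} M. Gromov, \emph{Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris \textbf{308} (1989), 67--70.
\bibitem[Hai]{Hai} R. Hain, \emph{Finiteness and Torelli spaces}, in Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74, 2006.
\bibitem[Ham]{Ham} U. Hamenst\"adt, \emph{Ergodicity of the absolute period foliation}, Israel J. Math. \textbf{225} (2018), 661--680.
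\bibitem[Ka]{Ka} M. Kapovich, \emph{Periods of abelian differentials and dynamics}, in Dynamics: topology and numbers, Contemp. Math. 744, 2020.
\bibitem[KUY]{KUY} B. Klingler, E. Ullmo and A. Yafaev, \emph{The hyperbolic Ax--Lindemann--Weierstrass conjecture}, Publ. Math. IH\'ES \textbf{123} (2016), 333--360.
\bibitem[KS]{KS} K. Kodaira and D. C. Spencer, \emph{A theorem of completeness of characteristic systems of complete continuous systems}, Amer. J. Math. \textbf{81} (1959), 477--500.
\bibitem[LW]{LW} C. Liverani and M. Wojtkowski, \emph{Ergodicity in Hamiltonian systems}, Dynamics Reported \textbf{4} (1995), 130--202.
\bibitem[Mc00]{Mc00} C. T. McMullen, \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic}, Ann. of Math. \textbf{151} (2000), 327--357.
\bibitem[Mc14]{Mc14} C. T. McMullen, \emph{Moduli spaces of isoperiodic forms on Riemann surfaces}, Duke Math. J. \textbf{163} (2014), 2271--2323.
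\bibitem[Mo]{Mo} C. C. Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. \textbf{88} (1966), 154--178.
\bibitem[NR]{NR} T. Napier and M. Ramachandran, \emph{Structure theorems for complete K\"ahler manifolds and applications to Lefschetz type theorems}, Geom. Funct. Anal. \textbf{5} (1995), 809--851.
\bibitem[PS]{PS} Y. Peterzil and S. Starchenko, \emph{Definability of restricted theta functions and families of abelian varieties}, Duke Math. J. \textbf{162} (2013), 731--765.
\bibitem[Ro]{Ro} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66, 1971.
\bibitem[Sim]{Sim} C. Simpson, \emph{Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compositio Math. \textbf{87} (1993), 99--113.
\bibitem[Siu]{Siu} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980), 73--111.
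\bibitem[Wi]{Wi} K. Winsor, \emph{Dynamics of the absolute period foliation of a stratum of holomorphic 1-forms}, arXiv:2109.12669.
\bibitem[Ya]{Ya} A. Yamada, \emph{Precise variational formulas for abelian differentials}, Kodai Math. J. \textbf{3} (1980), 114--143.
\bibitem[YC]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\bibitem[Za]{Za} A. Zahariuc, \emph{The Severi problem for abelian surfaces in the primitive case}, J. Math. Pures Appl. \textbf{158} (2022), 320--349.
\end{thebibliography}

\end{document}
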